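\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Minimal mass blowup and recollapse]{Minimal mass blowup and recollapse for the $L^2$-critical fractional Schr\"odinger equation}
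\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
$$i\pa_tu=D^\alpha u-|u|^{2\alpha/N}u,\qquad x\in\R^N.$$
For every $N\ge1$, $0<\alpha<2$, $E_0>0$ and $P_0\in\R^N$, we construct a smooth finite-time blowup solution with minimal mass, energy $E_0$ and momentum $P_0$. When $|P_0|^\alpha\gg E_0$, we follow it far from the blowup time. Backwards in time, the bubble expands to a maximal size and then collapses again, by a factor smaller than any power of $E_0/|P_0|^\alpha$.

For the half-wave equation $N=\alpha=1$, we also prove that every minimal mass blowup solution is global backwards in time if $|P_0|\le 2E_0$, does not disperse if $|P_0|>2E_0$, and stays close to a rescaled ground state during its whole lifespan if $|P_0|\gg E_0$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Setting of the problem}
Let $N\ge1$ and $0<\alpha<2$. This paper concerns the focusing $L^2$-critical equation
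\begin{equation}\label{eq}
i\pa_tu=D^\alpha u-f(u),\qquad f(u)=|u|^{p-1}u,\qquad p=1+\frac{2\alpha}N,
\end{equation}
on $\R^N$, where $D^\alpha$ has symbol $|\xi|^\alpha$. The case $N=\alpha=1$ is the cubic half-wave equation. Smooth solutions conserve
\begin{gather*}
M(u)=\int|u|^2,\qquad P(u)=\Im\int\bar u\nabla u,\\
E(u)=\frac12\|D^{\alpha/2}u\|_{L^2}^2-\frac1{p+1}\int|u|^{p+1}.
\end{gather*}
The symmetries are translations, rotations and reflections, phase shifts, time reversal, and the scaling $u\mapsto\lambda^{N/2}u(\lambda^\alpha t,\lambda x)$.

We use the following results of Frank--Lenzmann \cite{FL} and Frank--Lenzmann--Silvestre \cite[Proposition 3.1, Theorems 3 and 4]{FLS}. The sharp Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
E(u)\ge\frac12\|D^{\alpha/2}u\|_{L^2}^2\Big(1-\big(M(u)/M(Q)\big)^{\alpha/N}\Big)
\end{equation}
has an optimizer $Q$, unique up to symmetries, which is radial and satisfies
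$$D^\alpha Q+Q=Q^p,\qquad Q\in H^{1+\alpha}\cap C^\infty,\qquad Q(y)\sim\la y\ra^{-N-\alpha}.$$
The operators $L_+=D^\alpha+1-pQ^{p-1}$ and $L_-=D^\alpha+1-Q^{p-1}$ have essential spectrum $[1,\infty)$, and
\begin{equation}\label{ker}
\ker L_+=\operatorname{span}\{\pa_1Q,\dots,\pa_NQ\},\qquad L_-\ge0,\qquad\ker L_-=\operatorname{span}\{Q\}.
\end{equation}
By \eqref{GN}, solutions with $M(u)<M(Q)$ are bounded in $H^{\alpha/2}$. A solution with $M(u)=M(Q)$ whose $H^{\alpha/2}$ norm becomes infinite in finite time is called a \emph{minimal mass blowup solution}.

\subsection{Previous results}
For the local equation $\alpha=2$, minimal mass blowup solutions are explicit by the pseudo-conformal symmetry, and Merle \cite{Me} classified them. They are global in the past and scatter there.

For $N=\alpha=1$, Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed minimal mass blowup solutions with any energy $E_0>0$ and momentum $P_0$, by adapting the method of Rapha\"el and Szeftel \cite{RS}. They stated without proof that this extends to $N=1$, $1<\alpha<2$, and suggested an extension to higher dimensions. Georgiev and Li treated $\alpha=1$ in dimension two \cite{GL2} and, for radial solutions, in dimension three \cite{GL3}. Dinh \cite{Di} studied the limiting profile of such solutions. Above the minimal mass there are multi-bubble solutions \cite{CSZ,Zh}, Bourgain--Wang solutions \cite{KKP1}, and negative energy blowup solutions \cite{La,Pa,KKP2}. We know of no construction of minimal mass blowup for $\alpha<1$ or for $N\ge4$.

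The solutions of \cite{KLR,GL2,GL3} are described only near the blowup time. Their past is one of the three open questions of \cite{KLR}, where they are expected to connect scattering at $-\infty$ with blowup.

\subsection{Statement of the main results}
Let $\Lambda=\frac N2+y\cdot\nabla$. Define real functions $S,G\perp Q$ and positive constants $c_1,c_2,\omega$ by
\begin{gather*}
L_-S=\Lambda Q,\qquad L_-G=-\pa_1Q,\\
c_1=\tfrac12\la L_-S,S\ra,\qquad c_2=2\la L_-G,G\ra,\qquad\omega=\tfrac4\alpha-2.
\end{gather*}
The first theorem covers the whole range of dimensions and orders.

\begin{thm}[Existence of minimal mass blowup solutions]\label{thm1}
Let $N\ge1$, $0<\alpha<2$, $E_0>0$ and $P_0\in\R^N$. There are $t_0<0$ and a solution $u\in\bigcap_kC^1([t_0,0);H^k)$ of \eqref{eq} with
$$M(u)=M(Q),\qquad E(u)=E_0,\qquad P(u)=P_0,$$
of the form
\begin{equation}\label{form}
u(t,x)=\frac1{\lambda(t)^{N/2}}\,[Q+w(t)]\Big(\frac{x-x_c(t)}{\lambda(t)}\Big)e^{i\gamma(t)}.
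\end{equation}
Here $\|w(t)\|_{H^k}+\|w(t)/Q\|_{L^\infty}\lesssim_k|t|$ for all $k$. With $\lambda_*=(\alpha^2E_0/4c_1)^{1/\alpha}$, as $t\to0^-$,
\begin{equation}\label{asym}
\begin{gathered}
\lambda(t)=\lambda_*|t|^{2/\alpha}\big(1+O(t^2+|t|^\omega)\big),\\
x_c(t)=O(|t|^{4/\alpha-1}),\qquad\gamma(t)=\frac{1+o(1)}{\lambda_*^\alpha|t|}.
\end{gathered}
\end{equation}
In particular, $|t|\,\|D^{\alpha/2}u(t)\|_{L^2}\to\lambda_*^{-\alpha/2}\|D^{\alpha/2}Q\|_{L^2}$.
\end{thm}

The second theorem follows this solution backwards when the momentum is large. For $P_0\ne0$ set
$$\lambda_0=\Big(\frac{4c_2E_0}{|P_0|^2}\Big)^{\frac1{2-\alpha}},\qquad\delta=(\lambda_0^\alpha E_0)^{1/2},\qquad\Omega=\frac{\alpha E_0}{2\delta\sqrt{c_1}}.$$
Thus $\delta$ is a constant multiple of $(E_0/|P_0|^\alpha)^{1/(2-\alpha)}$. Let $\tau_\alpha=2\int_0^1(1-\zeta^\omega)^{-1/2}d\zeta$, and define $\Sigma_\alpha:[0,\tau_\alpha]\to[0,1]$ by
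$$\int_0^{\Sigma_\alpha(\tau)}\frac{d\zeta}{\sqrt{1-\zeta^\omega}}=\tau\quad\text{for }\tau\le\frac{\tau_\alpha}2,\qquad\Sigma_\alpha(\tau_\alpha-\tau)=\Sigma_\alpha(\tau).$$
Note that $\tau_1=\pi$ and $\Sigma_1=\sin$.

\begin{thm}[Recollapse at large momentum]\label{thm2}
Let $N\ge1$ and $0<\alpha<2$. For every $n\ge1$ there is $\delta_n>0$ such that the following holds when $\delta\le\delta_n$. There are
$$T=\tau_\alpha\Omega^{-1}(1+O(\delta^2))\qquad\text{and}\qquad t_n\in(-T,-T/2)$$
such that the solution of Theorem \ref{thm1} extends smoothly to $[t_n,0)$. On this interval it has the form \eqref{form}, with $\|w\|_{H^k}+\|w/Q\|_{L^\infty}\lesssim_{k,n}\delta$ and
\begin{equation}\label{loop}
\Big(\frac{\lambda(t)}{\lambda_0}\Big)^{\alpha/2}=\Sigma_\alpha\Big(\frac{\tau_\alpha|t|}T\Big)\big(1+O(\delta^2)\big).
\end{equation}
Moreover, $\lambda(t_n)=\delta^n\lambda_0$.
\end{thm}

For $\alpha=1$ this says that
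$$\lambda(t)=\frac{4c_2E_0}{|P_0|^2}\sin^2\Big(\frac{\pi t}T\Big)(1+O(\delta^2)),\qquad T=\frac{4\pi\sqrt{c_1c_2}}{|P_0|}(1+O(\delta^2)).$$

For $N=\alpha=1$, the Cauchy problem is locally well-posed in $H^{1/2}$, with continuous flow, conservation of $M,E,P$, and divergence of the $H^{1/2}$ norm at a finite end of the lifespan \cite[Appendix D]{KLR}. The third theorem concerns the whole lifespan. It applies to the solutions of \cite{KLR} as well as to ours.

\begin{thm}[Global dynamics for the half-wave equation]\label{thm3}
Let $N=\alpha=1$. Let $u\in C((T_-,T_+);H^{1/2})$ be any maximal solution with $M(u)=M(Q)$, energy $E_0$ and momentum $P_0$.
\begin{itemize}
\item[(i)] If $|P_0|\le2E_0$, then $T_-$ and $T_+$ are not both finite. In particular, if $u$ blows up at $t=0^-$, it is defined on $(-\infty,0)$.
\item[(ii)] If $|P_0|>2E_0$, then $\|u(t)\|_{L^4}^4\ge2|P_0|-4E_0>0$ for all $t$.
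\item[(iii)] There are universal $\eta_0,C>0$ such that, if $P_0\neq0$ and $E_0\le\eta_0|P_0|$, then $u$ has the form \eqref{form} for all $t\in(T_-,T_+)$, with
$$\|w(t)\|_{H^{1/2}}\le C\frac{E_0}{|P_0|},\qquad\lambda(t)\le C\frac{E_0}{|P_0|^2}.$$
\end{itemize}
\end{thm}

\noindent\emph{Comments on the results.}

\smallskip
\emph{1. Range and regularity.} Theorem \ref{thm1} proves the extension announced in \cite{KLR}, and includes weak dispersion $\alpha<1$ and powers $p$ arbitrarily close to $1$. No Cauchy theory in the energy space is used. For $N=\alpha=1$, it improves the regularity in \cite{KLR} from $H^{1/2+}$ to $H^\infty$, and the error in $\lambda$ from $O(t^3)$ to $O(t^4)$. The proof describes $u$ up to $O(|t|^J)$ for every $J$.

\emph{2. Role of the momentum.} For $\alpha=2$, a Galilean boost removes the momentum. For $\alpha<2$, the momentum acts as a restoring force on the scale. The picture expected in \cite{KLR} therefore fails: at large momentum, a minimal mass blowup solution of the half-wave equation never leaves a neighborhood of the rescaled ground states. Part (ii) of Theorem \ref{thm3} is immediate from the conservation laws, and complements (i). The bound on $\lambda$ in (iii) is sharp by Theorem \ref{thm2}. Convergence to a free wave is impossible for every $(E_0,P_0)$, for a simpler reason; see Remark \ref{rem}. For the failure of scattering at small mass, see \cite{KLR,BGLV}.

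\emph{3. What is not proved.} We do not decide whether the second collapse ends in a singularity. Theorem \ref{thm2} shows that it does to all orders in $\delta$. Backward global existence for $|P_0|>2E_0$ thus remains open. For $|P_0|\le2E_0$, we do not determine whether the solution is bounded, or decays in $L^4$, as $t\to-\infty$. We do not address uniqueness, and do not claim that our solution coincides with that of \cite{KLR}.

\emph{4. Sources of the method.} The first terms of our profile are those of \cite{KLR}. Expansions to arbitrary order appear in \cite{KKP2}, for an almost self-similar profile. Bourgain and Wang \cite{BW} used high order vanishing of the error to beat the polynomial growth of a linearized flow, whose analysis goes back to Weinstein \cite{We}. Cazenave and Naumkin \cite{CN} used nonvanishing solutions to handle rough nonlinearities. The proof of Theorem \ref{thm3} uses a localized virial identity, as in \cite{KLR,BHL}, and an argument of Yudovich \cite{Yu} with a loss of regularity as in \cite{BC}. Part (iii) is in the spirit of Banica's inequality \cite{Ba}.

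\medskip
\noindent\textbf{Notation and Definitions.} We write $\la g,h\ra=\Re\int\bar gh$, $\Theta=y\cdot\nabla$, $\pa=\pa_1$, and $Lg=L_+\Re g+iL_-\Im g$. The derivative $f'(W)$ is a real-linear symmetric multiplication operator. We set
$$|g|_\sigma=\|\la y\ra^\sigma g\|_{L^\infty},\qquad|g|_{\sigma,\ell}=\sum_{|\beta|\le\ell}|\pa^\beta g|_\sigma,\qquad\kappa=(N+\alpha)(p-1),$$
so that $Q^{p-1}\sim\la y\ra^{-\kappa}$. Let $\cY$ be the Fr\'echet space of smooth functions with $|\Theta^k\pa^\beta g|_{N+\alpha}<\infty$ for all $k,\beta$. By Lemma \ref{lemY}, it contains $Q,S,G$ and is preserved by the operations used below. A smooth function with values in $\R$ or $\cY$ is \emph{flat} if its Taylor series at the origin vanishes.

In Sections \ref{sec:sketch}--\ref{sec:exist} we assume, after a rotation, that $P_0=|P_0|\mathbf e$ with $\mathbf e=(1,0,\dots,0)$. We work there with functions that are even in each of $y_2,\dots,y_N$.

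\section{Sketch of the Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:sketch}

Put $u=\cT(s)V(s)$, where $\cT(s)g=\lambda^{-N/2}g\big(\frac{x-x_c}\lambda\big)e^{i\gamma}$ and
\begin{equation}\label{par}
\lambda_s=-b\lambda,\qquad(x_c)_s=\lambda v\mathbf e,\qquad\gamma_s=1,\qquad t_s=\lambda^\alpha.
\end{equation}
Then \eqref{eq} becomes
\begin{equation}\label{ren}
iV_s+ib\Lambda V-iv\pa V-D^\alpha V-V+f(V)=0.
\end{equation}
In Section \ref{sec:profile} we find a profile $W(b,v)$ and a law for $(b,v)$ which solve \eqref{ren} to infinite order. At each order we impose the critical mass, and this yields the solvability condition at the next order. The conservation of energy and momentum then reads
$$\lambda^\alpha E_0\approx c_1b^2+\frac{\lambda^2|P_0|^2}{4c_2}.$$
Since $\alpha<2$, the last term is negligible as $\lambda\to0$, but it forces $b=0$ near $\lambda=\lambda_0$. If $\delta$ is small, this happens within the range of validity of the profile, and the orbit returns to $\lambda=0$ (Section \ref{sec:mod}).

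The monotonicity formula of \cite{KLR,RS} needs $b>0$, which fails on the second half of the orbit. In Section \ref{sec:lin} we prove a polynomial bound for the linearized flow which is insensitive to the sign of $b$. Since the error is flat, this suffices for a fixed point argument (Section \ref{sec:exist}). The correction is pointwise much smaller than $Q$, so $V$ never vanishes and $f(V)$ is smooth.

\section{Approximate Blowup Profile}\label{sec:profile}

For a family $W(b,v)$ and a vector field $X=X_1\pa_b+X_2\pa_v$, let
\begin{equation}\label{Psi}
\Psi=iXW+ib\Lambda W-iv\pa W-D^\alpha W-W+f(W).
\end{equation}
Equivalently, with $\cF(W)=-i(D^\alpha W+W-f(W))$,
\begin{equation}\label{XW}
XW=\cF(W)-b\Lambda W+v\pa W-i\Psi.
\end{equation}

\begin{prop}[Approximate profile]\label{prop:W}
Near $(b,v)=(0,0)$ there are a smooth map $W$ with values in $\cY$ and a smooth vector field $X=O(b^2+v^2)$ with the following properties.
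\begin{itemize}
\item[(i)] $W=Q+ibS+ivG+O(b^2+v^2)$. The functions $\Psi$ and $M(W)-M(Q)$ are flat.
\item[(ii)] Let $\cE=E(W)$ and $q=P(W)\cdot\mathbf e$. Then $q=v(c_2+O(b^2+v^2))$. In the coordinates $(b,q)$, the function $\cE$ is even in each variable, and
$$\cE=c_1b^2+\frac{q^2}{4c_2}+O(b^4+q^4).$$
\item[(iii)] The identities $X\cE=-\alpha b\cE$ and $Xq=-bq$ hold exactly, and $Xb$ is even in $b$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1: Formal series.} We seek $W=\sum_{k\ge0}W_k$ and $X=\sum_{k\ge2}(B_k\pa_b+V_k\pa_v)$, where the index denotes the degree of homogeneity in $(b,v)$. Take $W_0=Q$ and $W_1=i(bS+vG)$. Then $\Psi$ and $M(W)-M(Q)$ vanish to second order.

Let $k\ge2$. Suppose that the terms of degree less than $k$ have been chosen so that these two functions vanish to order $k$, and call their parts of degree $k$ respectively $\Psi_k$ and $M_k$. Since $\Lambda$ and $\pa$ are skew-adjoint, \eqref{Psi} gives
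$$\Im\int\overline W\,\Psi=\tfrac12X\big(M(W)\big).$$
The field $X$ raises the degree by at least one, so the right side vanishes to order $k+1$. Hence $\la\Im\Psi_k,Q\ra=0$.

Adding the terms of degree $k$ leaves lower degrees unchanged. It cancels $\Psi_k$ and $M_k$ exactly when
\begin{gather*}
L_-\Im W_k=\Im\Psi_k,\qquad L_+\Re W_k=\Re\Psi_k-B_kS-V_kG,\\
2\la\Re W_k,Q\ra=-M_k.
\end{gather*}
By \eqref{ker} and Lemma \ref{lemY}, the first equation has a unique solution $\Im W_k\perp Q$, with coefficients in $\cY$. We have $\la S,\pa Q\ra=0$ and $\la G,\pa Q\ra=-c_2/2$. So for exactly one $V_k$, and any $B_k$, the second equation has a unique solution $\Re W_k\perp\pa Q$. Using $L_+\Lambda Q=-\alpha Q$ and $\la G,\Lambda Q\ra=0$, we get
$$\alpha\la\Re W_k,Q\ra=2c_1B_k-\la\Re\Psi_k,\Lambda Q\ra.$$
Thus the third equation determines $B_k$. This completes the induction.

Let $y^*=(-y_1,y_2,\dots,y_N)$. The problem and the normalizations are invariant under two reflections, so uniqueness at each step gives
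\begin{equation}\label{sym}
W(b,-v)(y)=W(b,v)(y^*),\qquad W(-b,v)(y)=\overline{W(b,v)(y^*)}.
\end{equation}

\textbf{Step 2: Summation.} By Borel's lemma, there are smooth $W$ and $X$ with these Taylor series. Indeed, it suffices to multiply the terms of degree $k\ge2$ by $\chi((b^2+v^2)/\epsilon_k)$, where $\chi$ is a cutoff and $\epsilon_k\to0$ fast enough. This preserves \eqref{sym} and proves (i).

By \eqref{sym}, $\cE$ is even in $b$ and $v$, while $q$ is even in $b$ and odd in $v$. The linear part of $q$ is $-2v\la G,\pa Q\ra=c_2v$. The functional $E+\frac12M$ is stationary at $Q$ with Hessian $L$, and $E(Q)=0$. So the quadratic part of $\cE$ is $\frac12\la LW_1,W_1\ra=c_1b^2+\frac14c_2v^2$. This proves (ii).

\textbf{Step 3: Exact conservation laws.} Pair \eqref{XW} with the gradients of $E$ and of $P\cdot\mathbf e$ at $W$. By the invariance and scaling properties of these functionals, $X\cE+\alpha b\cE$ and $Xq+bq$ are flat. In the coordinates $(b,q)$, write $\pa_b\cE=bh$, where $h$ is smooth, even in $b$, and $h(0)=2c_1$. Define $\widetilde X$ by
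\begin{equation}\label{Xt}
\widetilde Xq=-bq,\qquad\widetilde Xb=\frac{q\pa_q\cE-\alpha\cE}h.
\end{equation}
Then $\widetilde X$ satisfies (iii). The functions $(X-\widetilde X)q$ and $(X-\widetilde X)\cE$ are flat. Hence $bh\,(X-\widetilde X)b$ is flat, and so is $(X-\widetilde X)b$. We may therefore replace $X$ by $\widetilde X$ without affecting (i).
\end{proof}

We use $m=\cE^{1/2}\sim|b|+|v|$ to measure smallness. Note that
\begin{equation}\label{Xm}
Xm=-\tfrac\alpha2bm.
\end{equation}

\section{Modulation Equations}\label{sec:mod}

We now solve the system formed by \eqref{par} and $(b,v)_s=(X_1,X_2)$. By Proposition \ref{prop:W}(iii), it preserves the relations
\begin{equation}\label{level}
m^2=\lambda^\alpha E_0,\qquad q=\lambda|P_0|.
\end{equation}
For a solution on $[s_0,\infty)$, put $\rho(s)=\sup_{s'\ge s}m(s')$. This function is nonincreasing. Given $K\ge1$, we call the solution \emph{$K$-admissible} if $\rho\le\frac12$ and, for $s_0\le s\le s'$,
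\begin{equation}\label{adm}
m(s)\ge\rho(s)^K,\qquad\int_s^\infty m^2\le K\rho(s),\qquad\int_s^{s'}m\le K\log\frac1{\rho(s')}.
\end{equation}
It then follows that, for $J\geq0$,
\begin{equation}\label{adm2}
s'-s\le K\rho(s')^{-2K},\qquad\int_s^\infty\rho^{J+2K}\le K\rho(s)^{J+1}.
\end{equation}

\begin{lemma}\label{lem:ode}
The system has a solution satisfying \eqref{level} with $b>0$ for large $s$ and $(\lambda,x_c,t)\to0$ as $s\to\infty$.
\begin{itemize}
\item[(i)] It satisfies \eqref{asym} and $m\sim|t|$. It is $K_0$-admissible on $[s_0,\infty)$ for large $s_0$, with $K_0$ depending only on $N,\alpha$.
\item[(ii)] If $\delta$ is small, it extends to $t\in(-T,0)$, where $T=\tau_\alpha\Omega^{-1}(1+O(\delta^2))$. There $m\le2\delta$ and \eqref{loop} holds. Define $t_n\in(-T,-T/2)$ by $\lambda(t_n)=\delta^n\lambda_0$. The part $t\in[t_n,0)$ is $K_n$-admissible, with $K_n$ depending only on $n,N,\alpha$.
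\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:W}(ii),
$$\cE=b^2\big(c_1+O(m^2)\big)+\frac{q^2}{4c_2}\big(1+\theta(q)\big),$$
where $\theta$ is smooth and even, and $\theta(0)=0$. Let $z=m/\delta=(\lambda/\lambda_0)^{\alpha/2}$, with $z=0$ if $P_0=0$. Under \eqref{level} we have $q^2=4c_2m^2z^\omega$. Together with \eqref{Xm}, this gives
\begin{equation}\label{quad}
\Big(\frac bm\Big)^2\big(c_1+O(m^2)\big)=1-z^\omega\big(1+\theta(q)\big),\qquad m_t=-\frac{\alpha E_0}2\,\frac bm.
\end{equation}

\textbf{Step 1: Near the blowup time.} For small $\lambda$ we have $\lambda|P_0|\ll(\lambda^\alpha E_0)^{1/2}$, so \eqref{level} has a solution with $b>0$. Start the flow there. As $s$ increases, $b\sim m$ and $-m_s\sim m^2$. So the solution exists for all large $s$, and $m\to0$. Put $t=-\int_s^\infty\lambda^\alpha$, $x_c=-\mathbf e\int_s^\infty\lambda v$ and $\gamma=s$. Integrating \eqref{quad} gives
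$$m=\frac{\alpha E_0}{2\sqrt{c_1}}|t|\big(1+O(t^2+|t|^\omega)\big).$$
Now \eqref{asym} follows from \eqref{level}, $|(x_c)_t|\lesssim\lambda^{2-\alpha}|P_0|$ and $\gamma_t=\lambda^{-\alpha}$. The bounds \eqref{adm} follow from $\rho=m$ and $-m_s\sim m^2$.

\textbf{Step 2: The loop.} Let $\delta$ be small, and regard $F=z^\omega(1+\theta(q))$ as a function of $z\in(0,2]$, with $q=2\sqrt{c_2}\,\delta z^{2/\alpha}$. Then $zF'/F=\omega+O(\delta^2)$. So $F=1$ at exactly one point $z_\delta=1+O(\delta^2)$. For $\zeta=z/z_\delta\in(0,1]$ we have $F=\zeta^{\omega+O(\delta^2)}$, hence $1-F=(1-\zeta^\omega)(1+O(\delta^2))$. Therefore \eqref{quad} gives
\begin{equation}\label{zeta}
|\zeta_t|=\Omega\sqrt{1-\zeta^\omega}\,\big(1+O(\delta^2)\big).
\end{equation}
Backwards in time, $\zeta$ increases and reaches $1$ at a time $-T/2$, with $T$ as stated. At that time $b=0$, and $b_s\sim(2-\alpha)m^2>0$ by \eqref{Xt}. The system for $(b,q,\lambda)$ is invariant under $(s,b)\mapsto(-s,-b)$. So the solution continues up to $t=-T$, and $\lambda$ is symmetric about $-T/2$. On $[-T/2,0)$, \eqref{zeta} gives $\zeta=\Sigma_\alpha(\Omega|t|(1+O(\delta^2)))$. The function $\Sigma_\alpha$ is Lipschitz, and $\Sigma_\alpha(\tau)\sim\tau$ on $[0,\tau_\alpha/2]$. This proves \eqref{loop} on that half, and the other half follows by symmetry.

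It remains to check \eqref{adm}. We have $\rho=m$ for $t\ge-T/2$, while $\rho=z_\delta\delta$ and $m\ge\delta^{n+1}$ for $t_n\le t\le-T/2$. This gives the first bound. The second follows from $\int_s^\infty m^2=E_0|t|$, \eqref{zeta} and $E_0/\Omega\sim\delta$. Finally,
$$m\,ds=\frac{E_0\,dt}m\sim\frac{|d\zeta|}{\zeta\sqrt{1-\zeta^\omega}},$$
so $\int_s^{s'}m\lesssim1+n\log(1/\delta)+\log(1/\rho(s'))$. Since $\rho\le2\delta$, the third bound follows.
\end{proof}

\section{Backwards Bounds for the Linearized Flow}\label{sec:lin}

Fix a $K$-admissible solution with $\rho$ small. For $V=W+\eps$, equation \eqref{ren} reads
\begin{equation}\label{eps}
\eps_s=\cA\eps+i\big(\Psi+\cN(\eps)\big),
\end{equation}
where
\begin{gather*}
\cA=-i\cL-b\Lambda+v\pa,\qquad\cL=D^\alpha+1-f'(W),\\
\cN(\eps)=f(W+\eps)-f(W)-f'(W)\eps.
\end{gather*}
In the original variables, $\eps_s=\cA\eps$ is the free equation perturbed by a smooth bounded potential. It therefore has a propagator $\cU(s,s')$ on every $H^k$. For data in $H^\infty$, the function $\cT\eps$ is $C^1$ in time with values in every $H^k$. This justifies the computations below, in which $\Lambda\eps$ enters only through commutators or tested against $\cY$.

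\subsection{Tangent vectors}
Let
$$(Z_1,\dots,Z_5)=(iW,\Lambda W,\pa W,\pa_bW,\pa_vW),\qquad(d_1,\dots,d_5)=(3,2,2,1,1).$$

\begin{lemma}\label{lem:Z}
Modulo flat functions, $(X-\cA)Z_k\equiv\sum_jn_{jk}Z_j$ with $|n_{jk}|\lesssim m^{1+d_k-d_j}$. Moreover, $\la Z_j,W\ra$ is flat for each $j$.
\end{lemma}

\begin{proof}
We have $\cF'(W)=-i\cL$. The phase, translation and scaling properties of $\cF$ give
\begin{gather*}
\cF'(W)iW=i\cF(W),\qquad\cF'(W)\pa W=\pa\cF(W),\\
\cF'(W)\Lambda W=\Lambda\cF(W)+\alpha\big(\cF(W)+iW\big).
\end{gather*}
Apply $i,\Lambda,\pa,\pa_b,\pa_v$ to \eqref{XW} and use $[\pa,\Lambda]=\pa$. In the second case, use \eqref{XW} once more to eliminate $\cF(W)$. The result is
\begin{align*}
(X-\cA)Z_1&\equiv0,\\
(X-\cA)Z_2&\equiv-\alpha Z_1-\alpha bZ_2+(\alpha-1)vZ_3-\alpha X_1Z_4-\alpha X_2Z_5,\\
(X-\cA)Z_3&\equiv-bZ_3,\\
(X-\cA)Z_4&\equiv-Z_2-(\pa_bX_1)Z_4-(\pa_bX_2)Z_5,\\
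(X-\cA)Z_5&\equiv Z_3-(\pa_vX_1)Z_4-(\pa_vX_2)Z_5.
\end{align*}
The bounds follow since $X$ vanishes to second order. The last claim holds because $i,\Lambda,\pa$ are skew-adjoint and $M(W)-M(Q)$ is flat.
\end{proof}

\subsection{Energy bounds}

\begin{lemma}\label{lem:energy}
For $s\le s'$,
$$\|\cU(s,s')g\|_{H^{\alpha/2}}\lesssim m(s)^{-3}m(s')^{-1}\exp\Big(C\int_s^{s'}m\Big)\|g\|_{H^{\alpha/2}}.$$
\end{lemma}

\begin{proof}
Let $\eps(s)=\cU(s,s')g$, and write $\|\cdot\|$ for the $H^{\alpha/2}$ norm.

\textbf{Step 1: Decomposition.} Let $(Y_1,\dots,Y_5)=(iQ,\Lambda Q,\pa Q,i\Lambda Q,i\pa Q)$. At $m=0$ the $Z_j$ are $iQ,\Lambda Q,\pa Q,iS,iG$, and the matrix $\la Z_j,Y_k\ra$ is diagonal and invertible. So for small $m$ we can write
$$\eps=\sum_ja_jZ_j+\eta,\qquad\la\eta,Y_k\ra=0\quad(1\le k\le5).$$
Put $\nu=\la\eps,W\ra$ and
$$\cG_0=\|\eta\|^2+\frac{\nu^2}{m^2}+\sum_jm^{2d_j}a_j^2,\qquad\cG=\la\cL\eta,\eta\ra+\frac{\nu^2}{m^2}+\sum_jm^{2d_j}a_j^2.$$
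Then $m^3\|\eps\|\lesssim\cG_0^{1/2}\lesssim m^{-1}\|\eps\|$. By Lemma \ref{lem:Z},
\begin{equation}\label{etaQ}
|\la\eta,Q\ra|\lesssim|\nu|+m\|\eta\|+m^5|a|\lesssim m\,\cG_0^{1/2}.
\end{equation}
Since $\cL-L=O(m)$ on $L^2$, Lemma \ref{lem:coer} gives $\cG\sim\cG_0$. It now suffices to prove $|\cG_s|\lesssim m\cG$.

\textbf{Step 2: The coefficients.} Let $\mu_j=(a_j)_s+\sum_kn_{jk}a_k$. By Lemma \ref{lem:Z},
\begin{equation}\label{eta}
\eta_s=\cA\eta-\sum_j\mu_jZ_j+r,\qquad\|r\|\lesssim m^5|a|\lesssim m^2\cG^{1/2}.
\end{equation}
Pairing with the $Y_k$ gives $|\mu|\lesssim\cG^{1/2}$. The bounds on $n_{jk}$, together with $d_j\ge1$ and $|m_s|\lesssim m^2$, then give $|(m^{d_j}a_j)_s|\lesssim m\cG^{1/2}$.

Next, $\cL(iW)=-\cF(W)$, so \eqref{XW} yields
$$\nu_s=\la\eps,XW-\cF(W)+b\Lambda W-v\pa W\ra=-\la\eps,i\Psi\ra.$$
As $\Psi$ is flat, $|(\nu/m)_s|\lesssim m\cG^{1/2}$.

\textbf{Step 3: The quadratic form.} We have $\la\cL\eta,i\cL\eta\ra=0$. Hence, by \eqref{eta},
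\begin{align*}
\frac d{ds}\la\cL\eta,\eta\ra={}&\la[\cL,-b\Lambda+v\pa]\eta,\eta\ra-\la(Xf'(W))\eta,\eta\ra\\
&-2\sum_j\mu_j\la\eta,\cL Z_j\ra+2\la\cL\eta,r\ra.
\end{align*}
Here $[D^\alpha,\Lambda]=\alpha D^\alpha$, the coefficients of $\Theta f'(W)$ and $\pa f'(W)$ are bounded, and $Xf'(W)=O(m^2)$. So the first two terms and the last one are $O(m\cG)$. Up to $O(m)$ in $L^2$, the functions $\cL Z_j$ equal $0,-\alpha Q,0,i\Lambda Q,-i\pa Q$. The orthogonality conditions and \eqref{etaQ} give $|\la\eta,\cL Z_j\ra|\lesssim m\cG^{1/2}$. Thus $|\cG_s|\lesssim m\cG$.
\end{proof}

\subsection{Higher and weighted norms}
Let $\ell=2N+4$, and fix an integer $k_0>N$ such that
\begin{equation}\label{k0}
\vartheta:=\frac\ell{k_0-N}\le\frac12\min(1,p-1).
\end{equation}
For integers $k\ge k_0$, put
$$\|g\|_k=\|g\|_{H^k}+|g|_{N+\alpha},\qquad\|g\|_k^*=\|g\|_{H^k}+|g|_{N+\alpha,\ell}.$$

\begin{prop}\label{prop:U}
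For each $k\ge k_0$ there is $C_k$, depending only on $k,K,N,\alpha$, such that
$$\|\cU(s,s')g\|_k\le C_k\,\rho(s')^{-C_k}\|g\|_k^*\qquad\text{for }s_0\le s\le s'.$$
\end{prop}

\begin{proof}
Call a quantity \emph{tame} if it is at most $C\rho(s')^{-C}$, with $C$ depending only on $k,K,N,\alpha$. By \eqref{adm} and \eqref{adm2}, the quantities $s'-s$, $\sup_{[s,s']}m^{-1}$ and $\exp(C\int_s^{s'}m)$ are tame. Let $\eps(s)=\cU(s,s')g$.

\textbf{Step 1: Sobolev norms.} By Lemma \ref{lem:energy}, $\cU(s,s')$ has tame norm on $H^{\alpha/2}$. For $|\beta|=j\ge1$,
$$(\pa^\beta\eps)_s=\cA\pa^\beta\eps-jb\,\pa^\beta\eps+i[\pa^\beta,f'(W)]\eps.$$
Let $F_j=\sum_{|\beta|=j}\la\cL\pa^\beta\eps,\pa^\beta\eps\ra$ and $N_j=\|\eps\|_{H^{j+\alpha/2}}$. By interpolation, $N_j^2\lesssim|F_j|+N_{j-1}^2$. The commutator has order $j-1$, so the computation in Step 3 above gives
$$|(F_j)_s|\lesssim mN_j^2+N_jN_{j-1}\lesssim m|F_j|+m^{-1}N_{j-1}^2.$$
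By Gronwall's lemma and induction, $\cU(s,s')$ has tame norm on each $H^{j+\alpha/2}$. By interpolation, the same holds on $H^k$.

\textbf{Step 2: Weighted norms.} Let $\cU_0$ be the propagator without the potential:
$$\cU_0(s,s')=\cT(s)^{-1}\cT(s')\,e^{-i\tau D^\alpha},\qquad\tau=-\int_s^{s'}\Big(\frac\lambda{\lambda(s')}\Big)^\alpha.$$
By \eqref{par}, the ratios $(\lambda/\lambda(s'))^{\pm1}$ are tame on $[s,s']$. Hence so are $|\tau|$ and $|x_c(s)-x_c(s')|/\lambda(s')$. Lemma \ref{lem:free} then shows that $\cU_0(s,s')$ has tame norm from $|\cdot|_{\sigma,\ell}$ to $|\cdot|_\sigma$, for $0\le\sigma\le N+\alpha$.

Let $\sigma'=\min(\sigma+\kappa/2,N+\alpha)$. Duhamel's formula and \eqref{pot} give
$$\sup_{[s,s']}|\eps|_{\sigma'}\le C\rho(s')^{-C}\Big(|g|_{N+\alpha,\ell}+\sup_{[s,s']}\big(|\eps|_\sigma+\|\eps\|_{H^{k_0}}\big)\Big).$$
Step 1 controls $|\eps|_0$ by Sobolev embedding. After finitely many iterations we reach $\sigma=N+\alpha$.
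\end{proof}

\section{Existence of Minimal Mass Blowup Solutions}\label{sec:exist}

\begin{prop}\label{prop:fix}
For every $K$ there is $\rho_K>0$ with the following property. Along any $K$-admissible solution with $\rho(s_0)\le\rho_K$, equation \eqref{eps} has a solution on $[s_0,\infty)$ such that
\begin{equation}\label{flat}
\|\eps(s)\|_k\lesssim_{k,J,K}\rho(s)^J\qquad\text{for all }k\ge k_0,\ J\ge0.
\end{equation}
Two solutions obtained from the same orbit, with different $K$ or $s_0$, agree where both are defined.
\end{prop}

\begin{proof}
Let $\eps_0=0$ and
\begin{equation}\label{iter}
\eps_{j+1}(s)=-\int_s^\infty\cU(s,s')\,i\big(\Psi+\cN(\eps_j)\big)(s')\,ds'.
\end{equation}
Since $\Psi$ is flat, $\|\Psi\|_k^*\lesssim\rho^J$ for all $k,J$.

\textbf{Step 1: Contraction.} Let $J_0=C_{k_0}+2K$, and consider the unit ball for the norm $\sup_s\rho(s)^{-J_0}\|\eps(s)\|_{k_0}$. By Proposition \ref{prop:U}, \eqref{nl} and \eqref{adm2}, the map in \eqref{iter} sends it into the ball of radius $C\rho(s_0)$, with Lipschitz constant at most $C\rho(s_0)$. If $\rho_K$ is small, the iterates stay in the unit ball and converge to a fixed point $\eps$.

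\textbf{Step 2: Bounds of all orders.} Let $y_j=\|\eps_j\|_k$. By \eqref{nl} with one argument equal to zero, for every $J$,
$$y_{j+1}(s)\le C\rho(s)^J+C\int_s^\infty\rho^{-C_k}|\eps_j|_{N+\alpha}\,y_j.$$
Suppose that $\rho^{-C_k}|\eps_j|_{N+\alpha}\lesssim\rho^{2K}$ uniformly in $j$. Since $\rho$ is nonincreasing, induction on $j$ gives
$$y_j(s)\le C\rho(s)^J\exp\Big(C\int_s^\infty\rho^{2K}\Big)\lesssim\rho(s)^J.$$
The assumption holds for $k=k_0$ by Step 1. The conclusion for $k=k_0$ and all $J$ then implies the assumption for every $k$. Letting $j\to\infty$ gives \eqref{flat}.

The iterates are continuous in $L^2$ and bounded in every $H^k$. So $\eps$ and $\cN(\eps)$ are continuous in every $H^k$. Thus $u=\cT(W+\eps)$ solves \eqref{eq} and is $C^1$ in time with values in every $H^k$.

\textbf{Step 3: Consistency.} Two such solutions satisfy the same integral equation and \eqref{flat}, so they agree for large $s$ by Step 1. Since $f$ is locally Lipschitz, bounded $L^2$ solutions of \eqref{eq} are determined by their value at one time. So they agree throughout.
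\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Apply Proposition \ref{prop:fix} to the orbit of Lemma \ref{lem:ode}(i), with $s_0$ large. The solution $u=\cT(W+\eps)$ has the form \eqref{form} with $w=W-Q+\eps$, and
$$\|w\|_{H^k}+\|w/Q\|_{L^\infty}\lesssim\rho\sim|t|.$$
By \eqref{level} and \eqref{flat}, for every $J$,
\begin{gather*}
M(u)=M(Q)+O(m^J),\qquad E(u)=E_0+O(\lambda^{-\alpha}m^J),\\
P(u)=P_0+O(\lambda^{-1}m^J).
\end{gather*}
The components of $P(u)$ orthogonal to $\mathbf e$ vanish by parity. The left sides are conserved, so letting $t\to0^-$ proves Theorem \ref{thm1}.

If $\delta$ is small and $2\delta\le\rho_{K_n}$, apply Proposition \ref{prop:fix} to the part $t\in[t_n,0)$ of the orbit in Lemma \ref{lem:ode}(ii). This extends the same solution, with $\|w\|_k\lesssim\rho\le2\delta$. Theorem \ref{thm2} follows.
\end{proof}

\section{Global Dynamics for the Half-Wave Equation}

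In this section $N=\alpha=1$, and no symmetry is assumed.

\subsection{Variational estimates}

\begin{lemma}\label{lem:var}
There is $\eta_0>0$ such that, if $M(u)=M(Q)$ and $E(u)\le\eta_0\|D^{1/2}u\|_{L^2}^2$, then $u=\lambda^{-1/2}e^{i\gamma}(Q+w)\big(\frac{x-x_c}\lambda\big)$ with
$$\lambda\sim\|D^{1/2}u\|_{L^2}^{-2},\qquad\|w\|_{H^{1/2}}^2\lesssim\lambda E(u),\qquad\lambda P(u)^2\lesssim E(u).$$
\end{lemma}

\begin{proof}
Optimizing sequences for the Gagliardo--Nirenberg inequality converge to $Q$ in $H^{1/2}$, up to symmetries and subsequences; see \cite[Section 2]{KLR}. So for small $\eta_0$ we obtain the decomposition with $w$ small in $H^{1/2}$. By the implicit function theorem, we may arrange that $w\perp iQ,\Lambda Q,Q'$. The mass constraint gives $2\la w,Q\ra=-\|w\|_{L^2}^2$. By Lemma \ref{lem:coer},
$$\lambda E(u)=E(Q+w)=\tfrac12\la Lw,w\ra+O(\|w\|_{H^{1/2}}^3)\gtrsim\|w\|_{H^{1/2}}^2.$$
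Since $P(Q)=0$, we also have $\lambda|P(u)|=|P(Q+w)|\lesssim\|w\|_{H^{1/2}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(ii) and (iii)]
We have $|P_0|\le\|D^{1/2}u\|_{L^2}^2$. Hence
$$\|u\|_{L^4}^4=2\|D^{1/2}u\|_{L^2}^2-4E_0\ge2|P_0|-4E_0,$$
which is (ii). If $E_0\le\eta_0|P_0|$, then Lemma \ref{lem:var} applies at every time. It gives $\lambda\lesssim E_0/P_0^2$ and $\|w\|_{H^{1/2}}^2\lesssim E_0^2/P_0^2$.
\end{proof}

\subsection{Compactness away from the blowup point}
We normalize the Fourier transform so that multiplication by $\phi$ has kernel $\hat\phi(\xi-\eta)$. Then
\begin{equation}\label{comm}
i[D,\phi]\quad\text{has kernel}\quad\frac{|\xi|-|\eta|}{\xi-\eta}\,\widehat{\phi'}(\xi-\eta),
\end{equation}
and its norm on $L^2$ is at most $\|\widehat{\phi'}\|_{L^1}$. Also, $\frac d{dt}\int\phi|u|^2=\la u,i[D,\phi]u\ra$.

Suppose that $u$ has mass $M(Q)$ and blows up at a finite time $T_*$. Near $T_*$, Lemma \ref{lem:var} gives
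\begin{equation}\label{dec}
u=Q^\sharp+\tilde u,\qquad\|\tilde u\|_{L^2}^2\lesssim\lambda(t)\to0,\qquad\|D^{1/2}\tilde u\|_{L^2}\lesssim1,
\end{equation}
where $Q^\sharp=\lambda^{-1/2}e^{i\gamma}Q\big(\frac{x-x_c}\lambda\big)$. A priori, $\tilde u$ could carry energy to other points. The next lemma excludes this.

\begin{lemma}\label{lem:defect}
The center $x_c(t)$ has a finite limit $x_*$ as $t\to T_*$. If $\chi$ is smooth, vanishes near $x_*$, and has compactly supported derivative, then $\chi u(t)\to0$ and $\chi\tilde u(t)\to0$ in $H^{1/2}$.
\end{lemma}

\begin{proof}
By symmetry, assume that $T_*=0$ and that $u$ is defined for small $t>0$.

\textbf{Step 1: The blowup point.} Apply \eqref{comm} and \eqref{dec} with $\phi(x)=e^{-(x-x_c(t'))^2}$. This gives
$$1-e^{-(x_c(t)-x_c(t'))^2}\lesssim|t-t'|+o(1)\qquad\text{as }t,t'\to0.$$
So $x_c(t)$ converges, and we may assume $x_*=0$. The decay of $Q$ and $Q'$ gives $\chi Q^\sharp\to0$ in $H^1$. Thus $\chi u$ is bounded in $H^{1/2}$ and tends to $0$ in $L^2$. It suffices to bound $\chi u$ in $H^{2/3}$. By reflection, we may assume that $\chi$ is supported in $x\ge4r_0$, with $r_0>0$.

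\textbf{Step 2: Differences outside the light cone.} Let $g(t,x)=g_0(x-t)$, where $g_0$ is smooth and nondecreasing, $g_0=0$ for $x\le2r_0$, and $g_0=1$ for $x\ge3r_0$. For small $h\ne0$, put
$$u_h=u(\cdot+h),\qquad d=u_h-u,\qquad Y(t)=h^2+\int g|d|^2.$$
Then $Y(0^+)=h^2$, and
$$Y'\le\la d,(i[D,g]-g_x)d\ra+C\int g\big(|u|^2+|u_h|^2\big)|d|^2.$$
By \eqref{comm}, the kernel of $i[D,g]-g_x$ vanishes for $\xi,\eta>0$. For $\xi,\eta<0$ it is the kernel of $-2g_x$, whose contribution is nonpositive. For $\xi\eta<0$ it is bounded by $2|\widehat{g_x}(\xi-\eta)|$. In that region $|\xi|,|\eta|\le|\xi-\eta|$, and $|\hat d(\xi)|\le|h\xi||\hat u(\xi)|$. So the first term is at most $Ch^2$.

By Step 1 and the inequality $\|\phi\|_{L^{2n}}^2\lesssim n\|\phi\|_{H^{1/2}}^2$ \cite[Appendix D]{KLR}, the function $|u|^2+|u_h|^2$ has norm $O(n)$ in $L^n(\operatorname{supp}g)$ for all $n\ge2$. Also, $g|d|^2$ is bounded in $L^2$. H\"older's inequality therefore gives $Y'\le CnY^{1-2/n}$, with $C$ independent of $n$ and $h$. Hence
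$$Y(t)\le\big(|h|^{4/n}+2Ct\big)^{n/2}.$$
Choose $n=4\log(1/|h|)$. As long as $e^{-1}+2Ct\le e^{-3/4}$, we get $Y(t)\le|h|^{3/2}$. For $t\le r_0$ we have $g=1$ on the support of $\chi$. Thus $\|(\chi u)_h-\chi u\|_{L^2}\lesssim|h|^{3/4}$ uniformly for small $t$, and $\chi u$ is bounded in $H^{2/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}(i)}
Suppose that $T_-$ and $T_+$ are finite, and let $x_\pm$ be the blowup points. If $E_0=0$, Lemma \ref{lem:var} shows that $u$ is a solitary wave, which is global. So $E_0>0$. We will prove that
\begin{equation}\label{two}
|x_+-x_-|<T_+-T_-,\qquad P_0(x_+-x_-)=2E_0(T_+-T_-).
\end{equation}
This implies $|P_0|>2E_0$, as required. Fix $\phi\in C_c^\infty$ with $\phi(x)=x$ for $|x|\le1$. Let $\phi_R=R\phi(\cdot/R)$, with $R>|x_+|+|x_-|$.

\smallskip
\textbf{Step 1: Center of mass.} By \eqref{comm}, $\la u,i[D,\phi_R]u\ra$ is bounded uniformly in $R$ and $t$. As $R\to\infty$, it tends to $\la u,\operatorname{sgn}(-i\pa_x)u\ra$. Since $\int\phi_R|u|^2\to M(Q)x_\pm$ as $t\to T_\pm$, dominated convergence gives
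$$M(Q)(x_+-x_-)=\int_{T_-}^{T_+}\la u,\operatorname{sgn}(-i\pa_x)u\ra\,dt.$$
The integrand is at most $M(Q)$ in absolute value. It tends to $0$ as $t\to T_\pm$, by \eqref{dec} and because $Q$ is real. This proves the first part of \eqref{two}.

\smallskip
\textbf{Step 2: Localized virial identity.} For a real function $\theta$, let $A_\theta=-i(\theta\pa_x+\frac12\theta')$, and put $I_R=\la u,A_{\phi_R}u\ra$. Then
$$I_R'=\la u,i[D,A_{\phi_R}]u\ra-\frac12\int\phi_R'|u|^4.$$
This is a direct computation for smooth solutions, and it extends to $H^{1/2}$ by continuity of the flow. The operators $i[D,A_{\phi_R}]$ and $\frac12(\phi_R'D+D\phi_R')$ have kernels
$$\tfrac i2(|\xi|-|\eta|)(\xi+\eta)\widehat{\phi_R}(\xi-\eta)\quad\text{and}\quad\tfrac i2(|\xi|+|\eta|)(\xi-\eta)\widehat{\phi_R}(\xi-\eta).$$
These agree for $\xi\eta\ge0$, and otherwise differ by at most $|\widehat{\phi_R''}(\xi-\eta)|$. With $\psi_R=1-\phi_R'$, we obtain
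$$I_R'=2E_0-\la\psi_Ru,Du\ra+\frac12\int\psi_R|u|^4+O(R^{-1}).$$
For fixed $t$, $\psi_Ru\to0$ in $H^{1/2}$ as $R\to\infty$, so $I_R'\to2E_0$.

To dominate $I_R'$, fix a smooth $\chi$ that vanishes near $x_\pm$ and equals $1$ for $|x|\ge R_0$. By Lemma \ref{lem:defect}, $\chi u$ is bounded in $H^{1/2}$ on $(T_-,T_+)$. For $R\ge R_0+1$,
$$\la\psi_Ru,Du\ra=\la\psi_R\chi u,D(\chi u)\ra+\la\psi_Ru,D((1-\chi)u)\ra.$$
The first term is uniformly bounded. So is the second, because the supports are at distance at least $1$ and $D$ has kernel $-\pi^{-1}|x-x'|^{-2}$ off the diagonal. The quartic term is bounded by Sobolev embedding. Hence
\begin{equation}\label{vir}
\lim_{R\to\infty}\int_{T_-}^{T_+}I_R'\,dt=2E_0(T_+-T_-).
\end{equation}

\smallskip
\textbf{Step 3: Boundary values.} Fix $R$ and let $t\to T_\pm$. With $\theta=\phi_R-x_c(t)$, we have $I_R-x_c(t)P_0=\la u,A_\theta u\ra$ and $|\theta(x)|\lesssim|x-x_c(t)|$. Insert \eqref{dec}. Since $Q$ is real, $\la Q^\sharp,A_\theta Q^\sharp\ra=0$. Since $A_\theta Q^\sharp$ is bounded in $L^2$, the cross terms tend to $0$.

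For the remaining term, split $\theta=\theta_1+\theta_2$ by a smooth cutoff, with $\theta_1$ supported in $|x-x_\pm|\le2r$ and $\theta_2$ in $|x-x_\pm|\ge r$. Lemma \ref{lem:defect} gives $\la\tilde u,A_{\theta_2}\tilde u\ra\to0$. By \cite[Lemma F.1]{KLR},
$$|\la\tilde u,A_{\theta_1}\tilde u\ra|\lesssim\|\theta_1\|_{L^\infty}\|D^{1/2}\tilde u\|_{L^2}^2+\|\theta_1'\|_{L^\infty}\|\tilde u\|_{L^2}^2\lesssim r+o(1).$$
As $r>0$ is arbitrary, $I_R(t)\to x_\pm P_0$. Together with \eqref{vir}, this proves the second part of \eqref{two}. \qed

\smallskip
Along the loop of Theorem \ref{thm2}, $(x_c)_t\approx\lambda P_0/c_2$ has mean value $\approx2E_0/P_0$. So the loop is consistent with \eqref{two}.

\begin{remark}\label{rem}
No solution with mass $M(Q)$ satisfies $\|u(t)-e^{-itD}\varphi\|_{L^2}\to0$ as $t\to-\infty$. Indeed, write $e^{-itD}\varphi=\varphi_+(x-t)+\varphi_-(x+t)$. The densities $|u(t)|^2$ could not concentrate, so $u$ would be bounded in $H^{1/2}$ near $-\infty$ by Lemma \ref{lem:var}. As $\tau\to-\infty$, the solutions $u(t+\tau,x\pm\tau)$ would converge to $\varphi_\pm(x\mp t)$, weakly in $L^2$ and strongly in $L^3_{\rm loc}$. These limits would solve both \eqref{eq} and the free equation. Hence $\varphi_\pm=0$, contradicting the conservation of mass.
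\end{remark}

\appendix

\section{Decay and Coercivity Estimates for $L_+$ and $L_-$}

\begin{lemma}\label{lemY}
We have $Q\in\cY$. The operators $\pa_j,\Lambda,D^\alpha$ are continuous on $\cY$, and $W\mapsto f(W)$ is smooth from $\{W\in\cY:\|W/Q-1\|_{L^\infty}<\frac12\}$ to $\cY$. If $g\in L^2$ and $L_\pm g\in\cY$, then $g\in\cY$.
\end{lemma}

\begin{proof}
Let $\cR=(D^\alpha+1)^{-1}$. Its convolution kernel lies in $L^r$ for all $r\ge1$ close to $1$, and is $O(|y|^{-N-\alpha})$ for $|y|\ge1$ \cite[Appendix C]{FLS}. So $\cR$ is bounded for each norm $|\cdot|_\sigma$ with $0\le\sigma\le N+\alpha$. We claim that
\begin{equation}\label{boot}
\begin{gathered}
g\in L^2\cup L^\infty,\quad g=\cR(Vg)+h,\quad|V|\lesssim Q^{p-1},\quad|h|\lesssim Q\\
\Longrightarrow\quad|g|\lesssim Q.
\end{gathered}
\end{equation}
Indeed, finitely many applications of Young's inequality give $g\in L^\infty$. Each further use of the equation improves the decay exponent by $\kappa$, until it reaches $N+\alpha$.

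We prove $|\Gamma Q|\lesssim Q$ for $\Gamma=\Theta^k\pa^\beta$ by induction on $k$ and, for fixed $k$, on $|\beta|$. The induction hypothesis gives $\Gamma(Q^p)=pQ^{p-1}\Gamma Q+O(Q^p)$. Apply $\Gamma$ to $Q=\cR(Q^p)$ and use $[\Theta,\cR]=\alpha(\cR-\cR^2)$. This gives
$$\Gamma Q=\cR(pQ^{p-1}\Gamma Q)+O(Q),$$
so by \eqref{boot} we only need to know that $\Gamma Q\in L^2\cup L^\infty$.

If $k\ge1$, the induction hypothesis gives $|\Gamma Q|\lesssim\la y\ra Q\lesssim1$. If $k=0$ and $|\beta|=1$, we use $Q\in H^1$. If $k=0$ and $|\beta|\ge2$, a derivative $g$ of $Q$ of order $|\beta|-1$ satisfies $g=\cR(pQ^{p-1}g+h)$, with $h\in H^1$ and $Q^{p-1}\in W^{1,\infty}$. Multiplication by $Q^{p-1}$ preserves $H^\sigma$ for $0\le\sigma\le1$, and $\cR$ gains $\alpha$ derivatives. So $g\in H^1$. This proves $Q\in\cY$.

If $g\in L^2$ and $L_\pm g\in\cY$, then $g\in H^\infty$ by the same bootstrap, and the same induction gives $g\in\cY$.

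The formula $D^\alpha g(y)=c\int(2g(y)-g(y+z)-g(y-z))|z|^{-N-\alpha}dz$ gives $|D^\alpha g|_{N+\alpha}\lesssim|g|_{N+\alpha,2}$. Since $[D^\alpha,\Theta]=\alpha D^\alpha$, the operator $D^\alpha$ is continuous on $\cY$. Finally, $f(W)=Q^pf(W/Q)$, every $\Gamma(W/Q)$ is bounded, and $f$ is smooth away from $0$.
\end{proof}

Differentiating the rescaled equation for $Q$ now gives $L_+\Lambda Q=-\alpha Q$. The next estimate is standard; compare \cite{We,KLR}.

\begin{lemma}\label{lem:coer}
If $\eta\in H^{\alpha/2}$ is orthogonal to $iQ,\Lambda Q,\pa_1Q,\dots,\pa_NQ$, then
$$\la L\eta,\eta\ra\ge c\|\eta\|_{H^{\alpha/2}}^2-C\la\eta,Q\ra^2.$$
\end{lemma}

\begin{proof}
By \eqref{GN}, $Q$ minimizes $E$ at fixed mass, so $L\ge0$ on $Q^\perp$. If $\eta\perp Q$ and $\la L\eta,\eta\ra=0$, then $L\eta\in\R Q$. By \eqref{ker}, $\eta$ is then a real combination of $iQ,\Lambda Q,\pa_jQ$. The potentials are compact as forms on $H^{\alpha/2}$, so $L$ is coercive on the orthogonal complement of these functions and $Q$. To conclude, subtract from $\eta$ its projection on $Q$.
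\end{proof}

\section{Weighted Estimates}

\begin{lemma}\label{lem:free}
For $0\le\sigma\le N+\alpha$ and $\tau\in\R$, we have $|e^{-i\tau D^\alpha}g|_\sigma\lesssim\la\tau\ra^{N+3}|g|_{\sigma,\ell}$.
\end{lemma}

\begin{proof}
It suffices to bound the kernel of the multiplier $e^{-i\tau|\xi|^\alpha}\la\xi\ra^{-2N-4}$ by $C\la\tau\ra^{N+3}\la y\ra^{-N-\alpha}$. Near $\xi=0$, write $e^{-i\tau|\xi|^\alpha}=1+(e^{-i\tau|\xi|^\alpha}-1)$, and decompose the second term dyadically. After $N+2$ integrations by parts, the piece $|\xi|\sim2^j\le1$ contributes at most
$$C\la\tau\ra^{N+3}2^{j(N+\alpha)}\la2^jy\ra^{-N-2}.$$
Since $\alpha<2$, the sum over $j$ has the required bound. The rest of the symbol has $N+2$ derivatives in $L^1$, of norm $O(\la\tau\ra^{N+2})$.
\end{proof}

\begin{lemma}
Let $W=W(b,v)$ with $m$ small. For $0\le\sigma\le N+\alpha$,
\begin{equation}\label{pot}
|f'(W)g|_{\sigma+\kappa/2,\ell}\lesssim|g|_\sigma+\|g\|_{H^{k_0}}.
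\end{equation}
If $k\ge k_0$ and $|g|_{N+\alpha},|h|_{N+\alpha}$ are smaller than a constant independent of $k$, then
\begin{equation}\label{nl}
\begin{aligned}
\|\cN(g)-\cN(h)\|_k^*\lesssim_k{}&\big(|g|_{N+\alpha}+|h|_{N+\alpha}\big)\|g-h\|_k\\
&+\big(\|g\|_k+\|h\|_k\big)|g-h|_{N+\alpha}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Tile $\R^N$ by unit cubes $I$ with centers $y_I$, and put $Q_I=Q(y_I)$. On $I$ we have $|W|\sim Q_I$. In every $C^k(I)$ norm, the functions $W^{-1}$, $f(W)$ and $f'(W)$ are respectively $O(Q_I^{-1})$, $O(Q_I^p)$ and $O(Q_I^{p-1})$.

Since $H^{k_0}(I)\subset C^{k_0-N}(I)$, interpolation gives
$$\|g\|_{C^\ell(I)}\lesssim\|g\|_{L^\infty(I)}^{1-\vartheta}\|g\|_{H^{k_0}(I)}^\vartheta.$$
By \eqref{k0}, $\sigma\vartheta\le\kappa/2$. Hence
\begin{equation}\label{cube}
Q_I^{p-1}\|g\|_{C^\ell(I)}\lesssim\la y_I\ra^{-\sigma-\kappa/2}\big(|g|_\sigma+\|g\|_{H^{k_0}}\big),
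\end{equation}
which proves \eqref{pot}.

The function $f$ is multiplicative, so
$$\cN(g)=f(W)\,\Phi(g/W),\qquad\Phi(z)=f(1+z)-1-f'(1)z.$$
Here $\Phi$ is smooth on $|z|\le\frac12$ and vanishes to second order at $0$. Let $B$ be $H^k(I)$ or $C^\ell(I)$. For functions $z_1,z_2$ bounded by $\frac12$, the Moser product and composition estimates give
\begin{align*}
\|\Phi(z_1)-\Phi(z_2)\|_B\lesssim{}&\big(\|z_1\|_{L^\infty}+\|z_2\|_{L^\infty}\big)\|z_1-z_2\|_B\\
&+\big(\|z_1\|_B+\|z_2\|_B\big)\|z_1-z_2\|_{L^\infty}.
\end{align*}
Taking $z_1=g/W$ and $z_2=h/W$, we find
\begin{align*}
\|\cN(g)-\cN(h)\|_B\lesssim Q_I^{p-1}\Big[&\big(|g|_{N+\alpha}+|h|_{N+\alpha}\big)\|g-h\|_B\\
&+\big(\|g\|_B+\|h\|_B\big)|g-h|_{N+\alpha}\Big].
\end{align*}
For $B=H^k(I)$, square and sum over $I$. For $B=C^\ell(I)$, use \eqref{cube} with $\sigma=N+\alpha$. Together these give \eqref{nl}.
\end{proof}

\end{document}
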